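\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algorithm}[theorem]{Algorithm}

\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\prob}{Prob}
\DeclareMathOperator{\Cal}{Cal}
\DeclareMathOperator{\Dist}{Dist}
\DeclareMathOperator{\Sm}{Sm}

\title{\bf Sequential Calibration by Test Functions:\\ Lower and Upper Bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the optimal distance to calibration and the optimal smooth calibration error in forecasting $T$ binary outcomes are both $\Theta(\sqrt T)$. This settles a problem of Qiao and Zheng, whose lower bound was $\Omega(T^{1/3})$. The proof lets a test function evolve as a martingale. For the classical $\ell_1$ calibration error, the same point of view gives a lower bound of $\Omega(T^{13/23})$, improving on $\Omega(T^{0.54389})$, and an upper bound of $O(T^{21/32}\log^2T)$.
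\end{abstract}

\section{Introduction}

A forecaster is calibrated if rain falls on a fraction $p$ of the days on which she announces probability $p$. Foster and Vohra proved that she can come close to this ideal whatever the weather does \cite{fv98}, and that players who best respond to calibrated forecasts approach the set of correlated equilibria \cite{fv97}. How close she can come in $T$ days is much less well understood.

The answer depends on how error is measured. The classical $\ell_1$ error adds up the absolute bias accumulated at each forecast value. It can be held to $O(T^{2/3})$, and coin tossing forces $\Omega(\sqrt T)$. Both bounds stood for more than twenty years before being improved \cite{qv,ddfgko}.

The $\ell_1$ error is discontinuous in the forecasts. A continuous alternative is the distance from the forecasts to the nearest perfectly calibrated sequence \cite{bghn}. Qiao and Zheng showed that its optimal value lies between $\Omega(T^{1/3})$ and $O(\sqrt T)$, and left the true rate open \cite{qz}. Table \ref{tab} compares these bounds with ours.

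\begin{table}[h]
\centering
\begin{tabular}{c|c|c|}
 & Distance to calibration & $\ell_1$ error\\ \hline
Earlier lower bound & $\Omega(T^{1/3})$ \cite{qz} & $\Omega(T^{0.54389})$ \cite{ddfgko}\\ \hline
Earlier upper bound & $O(\sqrt T)$ \cite{qz,acrs} & $O(T^{2/3-\epsilon})$ \cite{ddfgko,explicit}\\ \hline
This paper & $\Theta(\sqrt T)$ & $\Omega(T^{0.5652})$ and $O(T^{0.6563})$\\ \hline
\end{tabular}
\caption{Optimal expected error after $T$ forecasts.}
\label{tab}
\end{table}

\paragraph{Contributions}
The test function form of calibration parallels the idea which Stein, Parrilo, and Ozdaglar apply to correlated equilibria \cite{spo}: a constraint conditioned on an action can be replaced by inequalities in which a test function of that action appears as a multiplier. The calibration constraints are likewise linear in the test function. We may therefore let the test function depend on the future, and replace it at each date by its conditional expectation. This leads to two results.

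\begin{itemize}
\item We settle the problem of Qiao and Zheng (Theorem \ref{thm:smooth}). A single random affine test function gives a lower bound of order $\sqrt T$, both for the distance to calibration and for the smooth calibration error.

\item We confine the exponent of the $\ell_1$ error to $[13/23,\,21/32]$ (Theorem \ref{thm:main}). The relevant test functions are now built from the conditional probabilities that all later chances of rain lie above, or below, a given number. The lower bound comes from a process for which both probabilities are often large. The upper bound comes from an inequality limiting how often this can happen. We do not determine the exact exponent, and we do not claim that our forecaster is computationally efficient.
\end{itemize}

\paragraph{Related literature}
The closest work is on forecasting.
\begin{itemize}
\item Kakade and Foster define calibration against Lipschitz test functions \cite{kf}. B{\l}asiok, Gopalan, Hu, and Nakkiran introduce the distance to calibration and relate it to these tests \cite{bghn}. Arunachaleswaran, Collina, Roth, and Shi give a deterministic forecaster with distance at most $2\sqrt T+1$ \cite{acrs}, which is the upper half of Theorem \ref{thm:smooth}.

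\item Qiao and Valiant prove an $\Omega(T^{0.528})$ bound for the $\ell_1$ error using a sign preservation game and a product construction \cite{qv}. Dagan, Daskalakis, Fishelson, Golowich, Kleinberg, and Okoroafor use a version of that game to obtain an oblivious $\Omega(T^{0.54389})$ lower bound and the first upper bound with exponent below $2/3$ \cite{ddfgko}. Section \ref{sec:l1} follows their framework, and Lemma \ref{lem:plan} and Algorithm \ref{alg} are variants of their reductions. The main new ingredients are Lemmas \ref{lem:golden} and \ref{lem:key}.

\item A recent preprint \cite{explicit} gives an explicit exponent below $2/3$. We recall it as about $0.663$, but have not been able to consult the text, so this comparison is unverified.
\end{itemize}

We also borrow tools from game theory.
\begin{itemize}
\item The minimax argument which lets the forecaster assume she knows nature's strategy is Hart's \cite{hart}.

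\item The process in Theorem \ref{thm:smooth} is a bounded martingale with variation of order $\sqrt T$, a phenomenon studied by Mertens and Zamir \cite{mz}.

\item The recursion in Lemma \ref{lem:golden} imitates the evaluation of a game tree with golden ratio leaf probabilities, as analyzed by Pearl \cite{pearl}.
\end{itemize}

Section \ref{sec:char} expresses the error measures through test functions and settles the Lipschitz case. Section \ref{sec:l1} treats the $\ell_1$ error. We end with open questions and an appendix of standard probabilistic facts.

\section{Characterizations of Calibration Error}
\label{sec:char}

We write $x^+=\max(x,0)$ and $x^-=\max(-x,0)$. For points or sets of reals, $A\le A'$ means that every point of $A$ is at most every point of $A'$; this is vacuous if either is empty. All implied constants are absolute.

\subsection{Test Functions}

\begin{definition}
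In the \textbf{forecasting game}, at each time $t=1,\ldots,T$ the forecaster chooses $p_t\in[0,1]$ and nature simultaneously chooses $y_t\in\{0,1\}$. Both observe the past and may randomize. Nature is \textbf{oblivious} if it ignores the forecasts. The \textbf{bias} at $p$ is $b(p)=\sum_{t:p_t=p}(y_t-p)$, and the forecasts are \textbf{perfectly calibrated} if $b\equiv0$.
\end{definition}

A test function $f:[0,1]\to[-1,1]$ acts on the bias by
\[
\langle f,b\rangle=\sum_pf(p)b(p)=\sum_{t=1}^Tf(p_t)(y_t-p_t).
\]

\begin{definition}
The \textbf{$\ell_1$ error} is $\Cal=\sum_p|b(p)|$. The \textbf{smooth error} $\Sm$ is the supremum of $\langle f,b\rangle$ over $1$-Lipschitz test functions. The \textbf{distance to calibration} $\Dist$ is the minimum of $\sum_t|p_t-p'_t|$ over sequences $p'$ which are perfectly calibrated for the same outcomes.
\end{definition}

We write $\Cal(T)$, $\Sm(T)$, and $\Dist(T)$ for the infimum over forecasters of the supremum over nature's strategies of the expected error. The following facts are standard.

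\begin{proposition}
\label{prop:char}
$\Cal$ is the maximum of $\langle f,b\rangle$ over all test functions, and $\Sm\le2\Dist$.
\end{proposition}

\begin{proof}
The maximum is attained by the sign of $b$. If $f$ is a $1$-Lipschitz test function, then $p\mapsto f(p)(y_t-p)$ is $2$-Lipschitz. Since $\sum_tf(p'_t)(y_t-p'_t)=0$ for perfectly calibrated $p'$, we get $\langle f,b\rangle\le2\sum_t|p_t-p'_t|$.
\end{proof}

\subsection{Lipschitz Test Functions}

Suppose nature moves the probability of rain slightly toward each outcome. The final probability is then positively correlated with every surprise along the way, and a test function can use it to detect all of them at once.

\begin{theorem}
\label{thm:smooth}
For every $T\ge1$,
\[
\frac{\sqrt T}{7}\le\Sm(T)\le2\Dist(T)\le4\sqrt T+2.
\]
The lower bound holds with an oblivious nature and affine test functions.
\end{theorem}

\begin{proof}
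The middle inequality is Proposition \ref{prop:char}. The last is the bound $\Dist(T)\le2\sqrt T+1$ of \cite{acrs}.

For the first, put $\eta=T^{-1/2}$ and $q_1=1/2$. Nature draws $y_t=1$ with conditional probability $q_t$ and sets
\[
q_{t+1}=q_t+\eta(y_t-q_t).
\]
This is a martingale with values in $[0,1]$, independent of the forecaster's private randomness. Take the test function $f(p)=q_{T+1}-p$.

Conditioning on everything through time $t$ replaces $q_{T+1}$ by $q_{t+1}$. Hence, for any forecaster,
\begin{align*}
\E[f(p_t)(y_t-p_t)]
&=\E\big[\big(q_t-p_t+\eta(y_t-q_t)\big)(y_t-p_t)\big]\\
&=\E[(q_t-p_t)^2]+\eta\,\E[q_t(1-q_t)].
\end{align*}
The conditional variance of $q_{t+1}$ is $\eta^2q_t(1-q_t)$, so $\E[q_t(1-q_t)]=(1-\eta^2)^{t-1}/4$. Summing over $t$ gives
\[
\E\langle f,b\rangle\ge\frac{1-(1-\eta^2)^T}{4\eta}\ge\frac{1-e^{-1}}4\sqrt T\ge\frac{\sqrt T}7.\qedhere
\]
\end{proof}

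\section{Bounding the $\ell_1$ Error}
\label{sec:l1}

The preceding proof has two parts. The forecaster is charged for straying from $q_t$, and she is charged for the noise in $y_t$ even if she does not stray. Discontinuous test functions make the second charge larger.

\begin{theorem}
\label{thm:main}
$\Cal(T)=\Omega(T^{13/23})$, even with an oblivious nature, and $\Cal(T)=O(T^{21/32}\log^2T)$.
\end{theorem}

\subsection{Random Search Methods}

To prove the lower bound, we let nature visit a random sequence of short intervals, tossing coins for a while with a probability taken from each. Positive bias left in an interval is safe if all later intervals lie above it, and negative bias is safe if they all lie below. The forecaster influences the sign, so both events need to be likely.

\begin{definition}
A \textbf{plan} with parameters $(S,a_+,a_-,\omega)$ is a random sequence $C_1,\ldots,C_N$ of open subintervals of $[0,1]$ of length $\omega$. It has finitely many possible values, may be empty, and satisfies $\E N\ge S$. Putting $C_k=\emptyset$ for $k>N$, we require that on the event $N\ge k$,
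\begin{align*}
\prob(C_k\le C_j\text{ for all }j>k\mid C_1,\ldots,C_k)&\ge a_+,\\
\prob(C_k\ge C_j\text{ for all }j>k\mid C_1,\ldots,C_k)&\ge a_-.
\end{align*}
\end{definition}

By averaging, it suffices to verify these inequalities conditional on any finer description of the past.

Reflecting a plan exchanges $a_+$ and $a_-$. The \textbf{product} of two plans replaces each interval of the first by an independent copy of the second, scaled to fit inside it. All four parameters multiply. For instance, the future lies above the current interval if this happens both in the current copy and in the outer plan, and these events are conditionally independent.

\begin{lemma}
\label{lem:plan}
Suppose there is a plan with parameters $(S,a,a,\omega)$, where $\omega\le1/9$. If $\omega^{-2}\le T\le S\omega^{-2}$, then an oblivious nature can force $\E\Cal=\Omega(a\omega T)$.
\end{lemma}

\begin{proof}
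We first make sure the plan is often long. Choose an initial segment, possibly empty, which maximizes the conditional expected number $S'$ of remaining intervals. Condition on it and delete it. The resulting plan has $\E N=S'\ge S\ge1$, and
\[
\E\binom N2=\sum_{k\ge1}\E[\one_{N\ge k}(N-k)]\le S'^2.
\]
Thus $\E N^2\le3S'^2$, and Proposition \ref{prop:standard} gives $\prob(N\ge S/2)\ge1/12$.

Let $L=\lfloor(9\omega)^{-2}\rfloor$ and $K=\lfloor T/L\rfloor$. Then $KL\ge T/2$ and $K\le162S$. Truncate the plan after $K$ intervals. This preserves the bounds $a$, and now
\begin{equation}
\label{eq:long}
L\,\E N=\Omega(T).
\end{equation}

Scale the plan into $[1/4,3/4]$, and let $q_k$ be the midpoint of $C_k$. In round $k\le N$, nature draws $L$ independent outcomes with mean $q_k$. Afterwards it plays all ones or all zeros, according to a fair coin. We may assume that the forecaster is deterministic.

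Let $b_k$ be the bias after round $\min(k,N)$. A run of ones cannot decrease any bias and a run of zeros cannot increase any, so
\begin{equation}
\label{eq:half}
\E\Cal\ge\tfrac12\,\E\sum_p|b_K(p)|.
\end{equation}

Define $A_k^+(p)=\prob(p\le C_j\text{ for all }j>k\mid C_1,\ldots,C_k)$, and define $A_k^-(p)$ with the inequality reversed. We test $b_k$ by
\[
\Psi_k=\sum_p\Big[\big(A_k^+(p)-\tfrac a2\big)b_k(p)^++\big(A_k^-(p)-\tfrac a2\big)b_k(p)^-\Big]\le\sum_p|b_k(p)|.
\]
Given $C_1,\ldots,C_{k-1}$, the bias $b_{k-1}$ is independent of the rest of the plan. The tower property therefore gives $\E\Psi_{k-1}=\E\Psi'_k$, where
\[
\Psi'_k=\sum_p\Big[\big(\one_{p\le C_k}A_k^+(p)-\tfrac a2\big)b_{k-1}(p)^++\big(\one_{p\ge C_k}A_k^-(p)-\tfrac a2\big)b_{k-1}(p)^-\Big].
\]
If $k>N$ then $\Psi_k=\Psi'_k$. Otherwise, condition on $C_1,\ldots,C_k$ and on the earlier rounds, and compare the sums term by term.

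Suppose $p\le C_k$. Then $A_k^+(p)\ge a$, so
\[
\psi(x)=\big(A_k^+(p)-\tfrac a2\big)x^+-\tfrac a2x^-
\]
is convex with slopes at least $a/2$. The term of $\Psi'_k$ is $\psi(b_{k-1}(p))$, and that of $\Psi_k$ is at least $\psi(b_k(p))$. By Jensen's inequality, each forecast of $p$ raises the expected value of $\psi$ by at least $\frac a2(q_k-p)\ge a\omega/8$. The case $p\ge C_k$ is symmetric.

If $p\in C_k$, then both $A_k^\pm(p)\ge a$. The term increases by at least
\[
\tfrac a2\big(|b_k(p)|+|b_{k-1}(p)|\big)\ge\tfrac a2|b_k(p)-b_{k-1}(p)|.
\]
Let $m$ be the number of times in the round with $p_t\in C_k$, and let $X$ be the sum of $y_t-q_k$ over those times. The total increase inside $C_k$ is at least $\frac a2(|X|-m\omega/4)$. Since $\E X^2\ge\frac3{16}\E m$, Proposition \ref{prop:moment} gives
\[
\E|X|\ge\frac{\E m}{18\sqrt L}\ge\frac\omega2\,\E m.
\]
So the expected increase inside $C_k$ is at least $(a\omega/8)\E m$.

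Each round thus contributes at least $a\omega L/8$ in expectation. Since $\Psi_0=0$, we obtain $\E\Psi_K\ge(a\omega L/8)\E N$. Now apply \eqref{eq:long} and \eqref{eq:half}.
\end{proof}

The next construction saves space by letting each stage use everything beyond the point where the previous stage actually ended.

\begin{lemma}
\label{lem:golden}
Let $\gamma=3/10$. For some $a\in(0,1]$ and $\omega\in(0,1)$ there is a plan with parameters $(a^{-2-\gamma}\omega^{-\gamma},a,a,\omega)$.
\end{lemma}

\begin{proof}
Let $\varphi=(\sqrt5-1)/2$, so that $\varphi+\varphi^2=1$. Choose $\sigma\in(0.27,0.28)$ such that, with $v=(1+2\sigma)/3$ and $\tau=v\sigma$,
\begin{equation}
\label{eq:fixed}
\sigma=\tfrac23\varphi\tau+\varphi^2(1-v+v\tau).
\end{equation}
Such a $\sigma$ exists because the right side is $0.27017\ldots$ at $0.27$ and $0.27225\ldots$ at $0.28$.

A \emph{tour} of $[0,1]$ produces a list of intervals, followed by a direction $D\in\{+,-\}$ and an endpoint $Z\in[0,1]$. Tours of other intervals are obtained by scaling. Reflection also reverses $D$. We define tours by induction on their depth.
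\begin{itemize}
\item The tour of depth $0$ lists the interval $(\sigma,1-\tau)$ and then tosses a coin. It returns $(D,Z)=(-,\sigma)$ with probability $\varphi$, and $(+,1-\tau)$ otherwise.
\item The tour of depth $d+1$ first runs a reflected tour of depth $d$ on $[0,2/3]$, obtaining $(D_1,Z_1)$. If $D_1=-$, it returns this pair. Otherwise it runs an independent reflected tour of depth $d$ on $[Z_1,1]$ and returns that tour's pair.
\end{itemize}

We claim that at every depth
\begin{equation}
\label{eq:invariant}
\prob(D=-)=\varphi,\qquad\E[Z\mid D=-]=\sigma,\qquad\E[1-Z\mid D=+]=\tau.
\end{equation}
This is clear at depth $0$. Assume it at depth $d$. Each stage returns $+$ with probability $\varphi$, so $\prob(D=+)=\varphi^2$. Given $D_1=+$, the second stage has width
\[
W=1-Z_1=\tfrac13+\tfrac23Z',
\]
where $Z'\in[0,1]$ has mean $\sigma$. Thus $\E W=v$, and independence gives $\E[1-Z\mid D=+]=v\sigma=\tau$. Given $D=-$, the tour ended in the first stage with probability $\varphi$ and in the second with probability $\varphi^2$. The mean endpoints in these cases are $\frac23\tau$ and $1-v+v\tau$. Now \eqref{eq:fixed} completes the proof of \eqref{eq:invariant}.

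Call a listed interval \emph{low} if $D=+$ and all later intervals, as well as $Z$, lie above it. Define \emph{high} symmetrically. Let $a_k^+$ and $a_k^-$ be the probabilities that the $k$th interval $C_k$ is low and high, given the coins tossed before it was listed. For the tour of depth $d$, put
\[
\Phi_d=\E\sum_k(a_k^+a_k^-)^{1+\gamma/2}|C_k|^\gamma.
\]
This quantity is unchanged by reflection, and $\Phi_0>0$.

An interval which is high in the first stage is high in the whole tour, which then stops. One which is low in the first stage remains low if the second stage returns $+$, and this has conditional probability $\varphi$. Intervals of the second stage keep their status. Therefore
\[
\Phi_{d+1}\ge\Big[\varphi^{1+\gamma/2}(2/3)^\gamma+\varphi\,\E W^\gamma\Big]\Phi_d.
\]
The first term in brackets exceeds $0.5091$. By concavity,
\[
\E W^\gamma\ge(1-\sigma)3^{-\gamma}+\sigma>0.73\cdot0.7192+0.27>0.795,
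\]
so the second exceeds $0.4913$. Hence $\Phi_d\ge1.0004^d\,\Phi_0$.

By induction, $a_k^\pm\ge\varphi^{d+2}$ and $|C_k|\ge3^{-d}/2$. Rounding these three numbers down to powers of two divides the intervals into $O(d^3)$ classes, and changes each term of $\Phi_d$ by a bounded factor. For large $d$ there is thus a class, with rounded values $(a_+,a_-,\omega_0)$ and expected size $S_0$, such that
\[
S_0(a_+a_-)^{1+\gamma/2}\omega_0^\gamma\ge1.
\]
Keep only the intervals of this class, and shrink them to length $\omega_0<1$. Membership in the class is determined by the earlier coins, so this is a plan with parameters $(S_0,a_+,a_-,\omega_0)$. Its product with its reflection proves the lemma, with $a=a_+a_-$ and $\omega=\omega_0^2$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:main}]
Take the plan of Lemma \ref{lem:golden}. It has $S>1$ and $S\omega^{-2}=(a\omega)^{-2-\gamma}$. Let $m$ be the least integer with $(S\omega^{-2})^m\ge T$. For large $T$ we have $\omega^m\le1/9$ and $\omega^{-2m}\le T$. Lemma \ref{lem:plan}, applied to the $m$-fold product, gives
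\[
\Cal(T)=\Omega\big((a\omega)^mT\big)=\Omega\big(T^{1-1/(2+\gamma)}\big)=\Omega(T^{13/23}).\qedhere
\]
\end{proof}

\subsection{Adaptive Discretization Methods}

\subsubsection{A rule for choosing signs}

A forecaster who knows the probability of rain can bias her forecast in either direction. She would like to choose the direction which she will later have a chance to undo.

\begin{definition}
A \textbf{labeling rule} reads a sequence $x_1,x_2,\ldots$ from an ordered set and labels each entry $+$ or $-$ before seeing the next. A label $+$ \textbf{survives} if all later entries are strictly larger. A label $-$ survives if all later entries are strictly smaller.
\end{definition}

\begin{proposition}
\label{prop:label}
Let $\alpha=4/63$ and $\beta=8/9$. For all $n$ and $s$ there is a deterministic labeling rule under which at most $3n^\alpha s^\beta$ labels survive, on every sequence of length at most $s$ from an ordered set of size $n$.
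\end{proposition}

We derive this from an inequality for two measures. Only the case of equal measures is needed, but the induction requires the general one.

Let $P$ be a finitely supported nonnegative measure on nonempty finite sequences, with total mass $|P|$. For a nonempty sequence $h$, let $P(h)$ be the mass of the sequences beginning with $h$. Let $P(h,+)$ be the mass of those among them whose remaining entries, if any, are all strictly larger than the last entry of $h$. Define $P(h,-)$ in the same way with smaller entries. Put
\[
F_h(P,Q)=\frac{\big(P(h,+)\,Q(h,-)\big)^{9/2}}{\big(P(h)\,Q(h)\big)^4},\qquad F(P,Q)=\sum_hF_h(P,Q),
\]
where $0/0=0$.

\begin{lemma}
\label{lem:key}
Let $M=2^{4/7}$. If all entries lie in $\{1,\ldots,2^d\}$, then $F(P,Q)\le M^d\sqrt{|P||Q|}$.
\end{lemma}

\begin{proof}
If $d=0$, then $P(h,+)=P(\{h\})$ and $Q(h,-)=Q(\{h\})$. So $F_h\le\sqrt{P(\{h\})Q(\{h\})}$, and the Cauchy--Schwarz inequality applies.

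We use induction on $d$ and, for fixed $d$, on the greatest length of a sequence in the supports. The claim is trivial if either measure is zero.

Split the entries into a lower and an upper half, and split both measures according to the half containing the first entry. Under this splitting $F$ is additive and $\sqrt{|P||Q|}$ is superadditive. Moreover, $F$ is unchanged if we reverse the order and exchange $P$ and $Q$. We may therefore assume that every sequence starts in the upper half. By homogeneity, we may also assume $|P|=|Q|=1$.

For a sequence $x$, let $\bar x$ be its longest prefix in the upper half. Let $P'$ be the restriction of $P$ to sequences with $\bar x=x$, let $P''=P-P'$, and let $Q'$ be the image of $Q$ under $x\mapsto\bar x$. For $h$ contained in the upper half, put $\xi_h=P'(h)/P(h)$. Let $\xi^*(x)$ be the maximum of $\xi_h$ over the nonempty prefixes $h$ of $\bar x$.

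For $z\in(0,1)$, let $\Sigma_z$ be the set of sequences $g$ in the upper half which have $\xi_g>z$ and have no shorter prefix with this property. Then $\xi^*(x)>z$ exactly when $x$ begins with a member of $\Sigma_z$, and that member is unique. Consequently
\begin{equation}
\label{eq:doob}
G(z):=Q(\xi^*>z)=\sum_{g\in\Sigma_z}Q(g),\qquad
P''(\xi^*>z)=\sum_{g\in\Sigma_z}P''(g)\le\frac{1-z}z|P'|.
\end{equation}
We estimate two parts of $F$, using the weight $\ell(z)=1-\frac34z^5$.

First let $F_1$ be the sum over $h$ contained in the upper half. For these $h$,
\[
P(h,+)=P'(h,+),\qquad Q(h)=Q'(h),\qquad Q(h,-)\le Q'(h,-),
\]
so $F_h(P,Q)\le\xi_h^4F_h(P',Q')$.

Fix $g\in\Sigma_z$. Restrict $P'$ and $Q'$ to sequences beginning with $g$, and erase all but the last entry of $g$. The hypothesis for $d-1$ shows that the terms $F_h(P',Q')$ with $h$ beginning with $g$ sum to at most $M^{d-1}\sqrt{P'(g)Q(g)}$. Write $\xi_h^4=\int_0^14z^3\one_{\xi_h>z}\,dz$ and apply the Cauchy--Schwarz inequality to the sum over $g$. This gives
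\begin{align}
F_1&\le M^{d-1}\int_0^14z^3\sqrt{|P'|G(z)}\,dz\notag\\
&\le\frac{M^d}2\int_0^1\Big(|\ell'(z)|G(z)+\frac{16z^6}{M^2|\ell'(z)|}|P'|\Big)dz\notag\\
&=\frac{M^d}2\Big(\int_0^1|\ell'|G\,dz+\frac{64}{45M^2}|P'|\Big).\label{eq:F1}
\end{align}

Next let $F_2$ be the sum over the remaining $h$, grouped according to $e=\bar h$. Restrict $P$ and $Q$ to sequences with $\bar x=e\ne x$ and erase $e$, obtaining measures $P_e$ and $Q_e$. The group contributes $F(P_e,Q_e)$. These measures live on shorter sequences, so
\begin{align*}
F_2\le M^d\sum_e\sqrt{|P_e||Q_e|}
&\le\frac{M^d}2\sum_e\Big(\frac{|P_e|}{\ell(\xi^*(e))}+\ell(\xi^*(e))|Q_e|\Big)\\
&\le\frac{M^d}2\Big(\int\frac{dP''}{\ell(\xi^*)}+\int\ell(\xi^*)\,dQ\Big).
\end{align*}
The last integral equals $1-\int_0^1|\ell'|G\,dz$. By \eqref{eq:doob}, the other is at most $|P''|+I|P'|$, where
\[
I=\int_0^1\Big(\frac1\ell\Big)'(z)\,\frac{1-z}z\,dz
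=\sum_{i\ge1}\frac{(3/4)^i}{5i-1}\le\sum_{i\ge1}\frac{(3/4)^i}{4i}=\frac{\ln4}4.
\]

When we add \eqref{eq:F1}, the terms containing $G$ cancel:
\[
F\le\frac{M^d}2\Big(1+|P''|+\Big(\frac{64}{45M^2}+\frac{\ln4}4\Big)|P'|\Big).
\]
Since $M^2>2.2$, the coefficient of $|P'|$ is less than $0.647+0.347<1$. As $|P'|+|P''|=1$, we conclude that $F\le M^d$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:label}]
Let $d=\lceil\log_2n\rceil$. First allow fractional labels: after reading $h$, the rule gives weight $\pi_h$ to $+$ and $1-\pi_h$ to $-$. Against a probability distribution $P$ on sequences of length at most $s$, the least expected surviving weight is
\[
\sum_h\min\{P(h,+),P(h,-)\}\le\sum_hP(h)^{8/9}F_h(P,P)^{1/9}\le s^{8/9}M^{d/9}.
\]
Here we used H\"older's inequality, the bound $\sum_hP(h)\le s$, and Lemma \ref{lem:key}.

By the minimax theorem, some $\pi$ achieves this bound on every sequence. Choosing the label of larger weight at most doubles it. Finally, $2M^{d/9}\le2(2n)^{4/63}\le3n^{4/63}$.
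\end{proof}

\subsubsection{The forecaster}

Let $T\ge2$, and set
\[
j_0=\big\lceil\tfrac{21}{64}\log_2T\big\rceil,\qquad J=\lceil\log_2T\rceil,\qquad n_0=2^{j_0},\qquad B=\lceil T/n_0^2\rceil.
\]
All forecasts will be multiples of $2^{-J}$. With this restriction the game is finite, so by the minimax theorem it suffices to do well against each fixed mixed strategy of nature. The forecaster then knows the conditional probability $q_t$ that $y_t=1$.

A \textbf{cell} of level $j\in\{j_0,\ldots,J\}$ is an interval $C=[c,c+w)$, where $w=2^{-j}$ and $c\in\{0,w,\ldots,1\}$. Its capacity is $L_j=B2^j$. We say that $q$ is \textbf{far below} $C$ if $q\le c-2w$, and \textbf{far above} $C$ if $q\ge c+3w$.

Each cell has two accounts, with initial balance zero. Using the $+$ account means forecasting $p=c-w$ and adding $y_t-p$ to its balance. Using the $-$ account means forecasting $p=c+2w$ and adding $p-y_t$.

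If $p\notin[0,1]$, the nearest endpoint is announced instead. This only reduces the absolute bias contributed by the account. By the triangle inequality, $\Cal$ is therefore at most the sum of the absolute final balances.

\begin{algorithm}
\label{alg}
Keep one labeling rule for each triple $(j,i,r)$, where $j$ is a level, $1\le2^i\le\min(L_j,T)$, and $r\in\{0,1,2\}$. At time $t$ proceed as follows.
\begin{itemize}
\item If some $+$ account has positive balance and $q_t$ is far below its cell, or some $-$ account has positive balance and $q_t$ is far above its cell, use one such account. Call this a \textbf{withdrawal}, and skip the remaining steps.
\item Otherwise make a \textbf{deposit} in the widest cell $C\ni q_t$ which has received fewer deposits than its capacity. Let $j$ be its level.
\item The deposit starts a new \textbf{visit} to $C$ if it is the first in $C$, or if $q$ was far below or far above $C$ at some deposit time since the previous deposit in $C$. The deposits numbered $2^i,\ldots,2^{i+1}-1$ within a visit form a \textbf{block} of rank $i$.
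\item If the deposit starts a block of rank $i$, give the block a counter $\kappa$. The first block of this rank in $C$ has counter $0$. Each later one takes the previous counter minus one if $q$ was far below $C$ at some deposit time since the previous such block began, and plus one otherwise. Label the block by submitting $(c,\kappa)$, ordered lexicographically, to the rule $(j,i,c/w\bmod3)$.
\item Use the account of $C$ whose sign is the label of the current block.
\end{itemize}
\end{algorithm}

The second step is always possible because $L_J\ge T$. Blocks of rank $i$ belong to distinct visits, each with at least $2^i$ deposits. So there are at most $L_j2^{-i}$ of them in one cell, and at most $T2^{-i}$ in all. We can thus take the rule $(j,i,r)$ from Proposition \ref{prop:label} with
\begin{equation}
\label{eq:sizes}
n\le4L_j2^{j-i},\qquad s\le T2^{-i}.
\end{equation}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm:main}]
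Let $\Lambda=3\ln T$. The values $y_t-q_t$ at the successive uses of an account, padded with zeros, are martingale differences. There are $O(T)$ accounts, each with at most $T^2$ runs of consecutive uses. By Proposition \ref{prop:standard}, with probability $1-O(T^{-2})$ every run of $m$ uses of an account of width $w$ satisfies
\begin{equation}
\label{eq:noise}
\Big|\sum(y_t-q_t)\Big|\le\sqrt{10m\ln T}\le wm+\Lambda/w.
\end{equation}
Since $\Cal\le T$ always, we may assume this event.

Apart from the noise $\pm(y_t-q_t)$, a deposit raises a balance by between $w$ and $2w$, and a withdrawal lowers it by at least $w$. A single use changes it by at most $3$. After the last use which starts from a positive balance, or from the outset if there is none, all uses are deposits. So \eqref{eq:noise} shows that every final balance is at least $-3-\Lambda/w$.

Call a deposit in a $+$ account \emph{uncleared} if $q$ is not far below its cell at any later deposit time. For a $-$ account, replace below by above. At a deposit time when $q$ is far below a cell, its $+$ balance is nonpositive, since otherwise a withdrawal would have been made. Apply \eqref{eq:noise} from the last such time, or from the start if there is none. Arguing symmetrically for $-$ accounts, we find that every account ends with
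\begin{equation}
\label{eq:balance}
|\text{balance}|\le3w\cdot\#\{\text{uncleared deposits}\}+3+\Lambda/w.
\end{equation}

We first sum the terms $3+\Lambda/w$ over the accounts which are used. Level $j_0$ contributes $O(n_0^2\Lambda)$. A cell of level $j>j_0$ is used only after its parent is full, so at most $2T/L_{j-1}$ such cells are used. They contribute $O(\Lambda T/B)=O(n_0^2\Lambda)$. The total over all levels is $O(T^{21/32}\log^2T)$.

Next we show that a block containing an uncleared deposit has a surviving label. Suppose the label is $+$ and the cell is $C$. From the start of the block onward, $q$ is never far below $C$ at a deposit time. This holds up to the uncleared deposit because the visit has not ended, and afterwards by definition. Any other cell served by the same rule lies entirely far below or far above $C$, so later submissions from other cells have larger $c$. Later submissions from $C$ have increasing counters. Thus the label survives.

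If the label is $-$, then $q$ is never again far above $C$ at a deposit time, and later submissions from other cells have smaller $c$. Successive blocks of the same rank in $C$ belong to different visits. They must therefore be separated by a deposit time when $q$ is far below $C$, so their counters decrease. Again the label survives.

A block of rank $i$ has at most $2^i$ deposits. By Proposition \ref{prop:label} and \eqref{eq:sizes}, the rule $(j,i,r)$ contributes to the first terms of \eqref{eq:balance} at most
\[
9w2^i(4L_j2^{j-i})^\alpha(T2^{-i})^\beta
=O\big(w^{1-\alpha}L_j^{1-\beta}T^\beta\big)
=O\big(w^{\beta-\alpha}B^{1-\beta}T^\beta\big).
\]
We used $2^i\le L_j$ and $\alpha+\beta=20/21<1$. Since $w\le1/n_0$ and $B=O(T/n_0^2)$, this is
\[
O\big(Tn_0^{\alpha+\beta-2}\big)=O\big(Tn_0^{-22/21}\big)=O(T^{21/32}).
\]
There are $O(\log^2T)$ rules, which completes the proof.
\end{proof}

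\section{Future Work}

The exponent of the $\ell_1$ error remains unknown. Neither of our exponents has been optimized, and the numerical inequalities behind both are strict. Lemma \ref{lem:key} also discards information: once a sequence leaves a half, the proof forgets that returning may destroy labels placed there. Can this be exploited?

Our forecaster is obtained through two applications of the minimax theorem. It would be useful to have one with the same guarantee which runs in polynomial time.

Finally, we have treated only binary outcomes. With more outcomes, Lipschitz test functions form a much larger class, and affine ones may no longer determine the rate of smooth calibration.

\appendix
\section{Moment and martingale inequalities}

\begin{proposition}[Paley--Zygmund; Azuma--Hoeffding]
\label{prop:standard}
If $N\ge0$ and $0<\E N^2<\infty$, then $\prob(N\ge\E N/2)\ge(\E N)^2/(4\E N^2)$. If $X$ is a sum of $m$ martingale differences bounded in absolute value by $1$, then $\prob(|X|>\lambda\sqrt m)\le2e^{-\lambda^2/2}$ for all $\lambda>0$.
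\end{proposition}

\begin{proposition}
\label{prop:moment}
If $X_0=0,X_1,\ldots,X_L$ is a martingale with increments bounded in absolute value by $1$, then $\E|X_L|\ge\E X_L^2/\sqrt{11L}$.
\end{proposition}

\begin{proof}
Let $v_t\le1$ be the conditional variance of $X_t-X_{t-1}$. Expanding the fourth power gives
\[
\E[X_t^4-X_{t-1}^4]\le\E\big[v_t(6X_{t-1}^2+4|X_{t-1}|+1)\big]\le8\E X_L^2+3\E v_t.
\]
Since $\sum_t\E v_t=\E X_L^2$, we get $\E X_L^4\le11L\,\E X_L^2$. The claim follows from H\"older's inequality $(\E X_L^2)^3\le(\E|X_L|)^2\,\E X_L^4$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{acrs} E. R. Arunachaleswaran, N. Collina, A. Roth, and M. Shi. An elementary predictor obtaining $2\sqrt T+1$ distance to calibration. In \emph{SODA}, 2025.

\bibitem{bghn} J. B{\l}asiok, P. Gopalan, L. Hu, and P. Nakkiran. A unifying theory of distance from calibration. In \emph{STOC}, 2023.

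\bibitem{ddfgko} Y. Dagan, C. Daskalakis, M. Fishelson, N. Golowich, R. Kleinberg, and P. Okoroafor. Breaking the $T^{2/3}$ barrier for sequential calibration. In \emph{STOC}, 2025.

\bibitem{explicit} \emph{Explicit asymptotic bounds for sequential calibration beyond $T^{2/3}$}. As cited in M. Fishelson and M. Mohri, High-dimensional online calibration from harmonic weights, arXiv:2610.07740, 2026.

\bibitem{fv97} D. P. Foster and R. V. Vohra. Calibrated learning and correlated equilibrium. \emph{Games and Economic Behavior}, 21:40--55, 1997.

\bibitem{fv98} D. P. Foster and R. V. Vohra. Asymptotic calibration. \emph{Biometrika}, 85:379--390, 1998.

\bibitem{hart} S. Hart. Calibrated forecasts: the minimax proof. arXiv:2209.05863, 2022.

\bibitem{kf} S. M. Kakade and D. P. Foster. Deterministic calibration and Nash equilibrium. \emph{Journal of Computer and System Sciences}, 74:115--130, 2008.

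\bibitem{mz} J.-F. Mertens and S. Zamir. The maximal variation of a bounded martingale. \emph{Israel Journal of Mathematics}, 27:252--276, 1977.

\bibitem{pearl} J. Pearl. Asymptotic properties of minimax trees and game-searching procedures. \emph{Artificial Intelligence}, 14:113--138, 1980.

\bibitem{qv} M. Qiao and G. Valiant. Stronger calibration lower bounds via sidestepping. In \emph{STOC}, 2021.

\bibitem{qz} M. Qiao and L. Zheng. On the distance from calibration in sequential prediction. In \emph{COLT}, 2024.

\bibitem{spo} N. D. Stein, P. A. Parrilo, and A. Ozdaglar. Correlated equilibria in continuous games: characterization and computation. arXiv:0812.4279, 2008.

\end{thebibliography}
\end{document}
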